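\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Yi}{\mathbf Y^\imath}
\newcommand{\M}{\mathfrak M}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathsf K}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfb}{\mathsf b}
\newcommand{\St}{\mathrm{St}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
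\newcommand{\hf}{\tfrac12}

\begin{document}
\title{Twisted Yangians and $\sigma$-quiver varieties of type ADE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the twisted Yangian of every split or quasi-split symmetric pair $(\g,\kk)$ of type ADE, in its Drinfeld type presentation, acts by convolution on the equivariant cohomology of $\sigma$-quiver varieties. The Cartan currents act by tautological classes, and $\kk$ acts by Lagrangian cycles. The varieties come in two types, and for one of them the cohomology has to be tensored with a spin module. For semisimple $\kk$, we construct all finite-dimensional irreducible $\kk$-modules from the top homology of fibers, and we obtain a geometric branching rule from $\g$ to $\kk$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\g$ be a simple Lie algebra of type ADE. Nakajima \cite{Na98} showed that $U(\g)$ acts on the homology of quiver varieties by Lagrangian correspondences, and that the top homology groups of the fibers are the irreducible $\g$-modules. Varagnolo \cite{Va00} extended this action to the Yangian, using its Drinfeld presentation. Maulik and Okounkov \cite{MO19} constructed Yangian actions from stable envelopes.

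Twisted Yangians play the role of Yangians for symmetric pairs $(\g,\kk)$. Their Drinfeld type presentations were found by Lu, Wang and Zhang \cite{LWZ23,LWZ25} for split pairs, and by Lu and Zhang \cite{LZ24} for quasi-split pairs. The first application proposed in \cite{LZ24} is a geometric realization. The convolution constructions of twisted Yangians and of their $q$-analogs that we know of use flag varieties of classical groups, and they give type AIII; see \cite{DM19,SW24,LXY26}.

The varieties that should cover all types are the $\sigma$-quiver varieties of Li \cite{Li19}, which are fixed loci of symplectic involutions of quiver varieties. Li conjectured that $U(\kk)$ maps nontrivially to the top homology of their Steinberg varieties, and he constructed K-matrices from stable envelopes. Nakajima \cite{Na25} computed these K-matrices in examples and identified the resulting algebras there with known twisted Yangians. He also pointed out that the construction requires compatible polarizations, which is a real restriction.

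\subsection{Goal}
Our goal is to prove the analogs of the theorems of Varagnolo and Nakajima for $\sigma$-quiver varieties. We treat all ADE diagrams, all diagram involutions $\tau$ (including $\tau=\mathrm{id}$) and all framings, with no assumption on polarizations.

\subsection{Geometric realization}
A $\sigma$-quiver variety $X=X(W)$ is attached to a framing $W$ with a bilinear form, whose symmetry can be of two types. If $\tau$ fixes a node, we call them the \emph{tensor type} and the \emph{spin type}. If $\tau$ fixes no node, both count as tensor type. In type $A_1$ the tensor type gives cotangent bundles of maximal orthogonal Grassmannians, and the spin type gives those of Lagrangian Grassmannians.

Suppose that the type is spin and that $\tau$ fixes at least two nodes. Let $\cS$ be the algebra with generators $\gamma_i$, for $i=\tau i$, and relations
\[
\gamma_i^2=1,\qquad \gamma_i\gamma_j=(-1)^{c_{ij}}\gamma_j\gamma_i .
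\]
In all other cases let $\cS=\C$. We put $\gamma_i=1$ whenever $\gamma_i$ is not a generator. Let $Z$ be the Steinberg variety of $X$, and let $\A$ be the image of the convolution algebra $H^T_*(Z)$ in $\End H_T^*(X)$. Let $\Yi$ be the twisted Yangian, with currents $h_i(u)$ and $b_i(u)$.

\begin{thmA}
For every $\sigma$-quiver variety of type ADE there is an algebra homomorphism
\[
\Yi\longrightarrow \A\otimes\cS,\qquad h_i(u)\mapsto \varkappa_i(u)\,\xi_i(u)\otimes1,\qquad b_i(u)\mapsto \sfb_i(u)\otimes\gamma_i .
\]
Here $\xi_i(u)$ is the tautological class \eqref{xi}, and $\sfb_i(u)$ is a matrix entry of a stable envelope, up to a locally constant factor. The scalar $\varkappa_i(u)$ is
\[
\varkappa_i(u)=\begin{cases}
1-\frac1{4u^2}&\text{if $i=\tau i$ and the type is spin},\\
1\pm\frac1{4u}&\text{if }c_{i,\tau i}=-1,\\
1&\text{otherwise.}\end{cases}
\]
The subalgebra $U(\kk)$ is mapped to Lagrangian cycles tensored with $\cS$. For each type, the kernels of these homomorphisms, as $W$ varies, have zero intersection.
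\end{thmA}

This proves Li's conjecture whenever $\cS=\C$, and a corrected form of it in the remaining cases. The correction is forced by the formula for $h_i(u)$, already when $X$ is a point. In that case $\kk$ acts by the spin representation $b_{i,0}\mapsto\pm\frac{\sqrt{-1}}2\gamma_i$ for $i=\tau i$; cf.\ \cite{HKL15}.

\subsection{Application}
Suppose that $\kk$ is semisimple, which excludes only type AIII. Let $G$ be the simply connected group of $\g$, and let $K\subset G$ be the connected subgroup with Lie algebra $\kk$. Let $G_W$ be the isometry group of $W$, and let $S$ be a simple $\cS$-module. A \emph{sign twist} of a $\kk$-module is its pullback by an automorphism $b_{i,0}\mapsto\pm b_{i,0}$.

\begin{thmB}
Up to a sign twist, every finite-dimensional irreducible $\kk$-module is isomorphic to $E\otimes S$, where $E$ is a simple module of the algebra $H_{\rm top}(Z)^{G_W}$ of some $\sigma$-quiver variety. The tensor type gives the $K$-modules, and the spin type gives all the others.
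\end{thmB}

By the decomposition theorem, $E$ is the multiplicity space of an equivariant local system in the top homology of a fiber of $X$ over the affine quiver variety. So Theorem B is a Springer type construction. It applies, for example, to $(E_8,\mathfrak{so}_{16})$. Theorem~\ref{thm:springer} also identifies the branching multiplicities from $\g$ to $\kk$ with multiplicities for the convolution algebra. We do not prove that every simple module of $H_{\rm top}(Z)^{G_W}$ gives an irreducible $\kk$-module.

\subsection{Method}
The geometric K-matrices are those of Li. We normalize stable envelopes with no signs at all, so that the reflection equation always holds. We then restore the usual R-matrix by a cocycle twist, in the manner of Scheunert \cite{Sch79}. This twist is the source of $\cS$. The current generators come from a Gauss decomposition, as in \cite{LWZ23,LZ24}. Their relations follow from two limits of the reflection equation and from the commutation of stable envelopes with tautological classes. The use of such commutation relations goes back to \cite{MO19}.

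\subsection{Organization}
Section~\ref{sec:pre} contains preliminaries. The K-matrices are constructed in Section~\ref{sec:K}, and the current relations are verified in Section~\ref{sec:GD}. Theorem A is proved in Section~\ref{sec:types}, and Theorem B in Section~\ref{sec:springer}.

\section{Twisted Yangians and $\sigma$-quiver varieties}\label{sec:pre}

In this section we fix notation and state the results that we quote.

\subsection{Twisted Yangians}
Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, and write $i\sim j$ if $c_{ij}=-1$. Let $\mathsf h$ be the Coxeter number and $\Omega$ the Casimir tensor, with $(\alpha_i,\alpha_i)=2$. Fix a diagram involution $\tau$. Then $\kk$ is the fixed subalgebra of the involution
\begin{equation}\label{theta}
\theta(e_i)=-f_{\tau i},\qquad \theta(f_i)=-e_{\tau i}.
\end{equation}
Put $y_i=e_i-f_{\tau i}\in\kk$. Choose a connected subdiagram $I_\tau$ containing one node $\bar\imath$ from each orbit $\{i,\tau i\}$.

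We use the reduced presentation of $\Yi$ from \cite[Thm.~3.9]{LZ24}, and from \cite{LWZ25} for $\tau=\mathrm{id}$, with $\hbar=1$.

\begin{dfn}
The algebra $\Yi$ is generated by the coefficients of $h_i(u)=1+\sum_{r\ge0}h_{i,r}u^{-r-1}$ and $b_i(u)=\sum_{r\ge0}b_{i,r}u^{-r-1}$. Extend $b_j[z^r]=b_{j,r}$ linearly. The defining relations are
\begin{gather}
[h_{i,r},h_{j,s}]=0,\qquad h_{\tau i,0}=-h_{i,0},\label{R1}\\
h_i(u)\,b_{j,r}\,h_i(u)^{-1}=b_j\Big[z^r\,\frac{(u-z+\frac{c_{ij}}2)(u+z-\frac{c_{\tau i,j}}2)}{(u-z-\frac{c_{ij}}2)(u+z+\frac{c_{\tau i,j}}2)}\Big],\label{R2}\\
[b_{j,r+1},b_{i,s}]-[b_{j,r},b_{i,s+1}]=\tfrac{c_{ij}}2\{b_{j,r},b_{i,s}\}-2\delta_{\tau j,i}(-1)^rh_{i,r+s+1},\label{R3}\\
[b_{j,r},b_{i,s}]=\delta_{\tau j,i}(-1)^rh_{i,r+s}\qquad(c_{ij}=0),\label{R4}\\
[b_{j,0},[b_{j,0},b_{i,0}]]=4\delta_{\tau j,i}\,b_{j,0}-\delta_{\tau j,j}\,b_{i,0}\qquad(c_{ij}=-1).\label{R5}
\end{gather}
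\end{dfn}

Here \eqref{R2} is expanded in $u^{-1}$. Clearing denominators gives relations (3.2)--(3.4) of \cite{LZ24}. For the filtration $\deg b_{i,r}=\deg h_{i,r}=r$ one has $\operatorname{gr}\Yi=U(\g[z]^\theta)$, where $\theta$ also sends $z$ to $-z$ \cite[Cor.~3.8]{LZ24}, \cite{LWZ25}. We identify the symbol of $b_{i,r}$ with $(e_i-(-1)^rf_{\tau i})z^r$. The elements of degree zero form $U(\kk)$.

\subsection{Quiver varieties}
For an $I$-graded space $W$ of dimension $w$, let $\M(W)=\bigsqcup_v\M(v,W)$ be Nakajima's quiver variety. Our stability condition is that a representation is generated by the image of $W$. The component $\M(v,W)$ has \emph{weight} $\mu=\sum(w_i\omega_i-v_i\alpha_i)$ and \emph{degree} $\nu=(v,w)\in\Lambda=\Z^I\times\Z^I$. Let $\pi:\M(W)\to\M_0(W)$ be the map to the affine quiver variety, and let $\V_i$ be the tautological bundles.

The group $\C^\times$ scales all arrows by a character $q$. We specialize $c_1(q)=-\hf$ throughout, so an arrow raises equivariant weights by $\hf$. By the \emph{roots} of $\V_i$ or $W_i$ we mean their equivariant Chern roots minus $\mathsf h/4$. With products over roots, put
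\begin{equation}\label{xi}
\xi_i(u)=\prod_{a\in W_i}\frac{u-a+\hf}{u-a-\hf}\;\prod_{k\in I}\prod_{a\in\V_k}\frac{u-a-\frac{c_{ik}}2}{u-a+\frac{c_{ik}}2}.
\end{equation}

The normal bundle of $\M(W_1)\times\M(W_2)$ in $\M(W_1\oplus W_2)$ is $N_{12}\oplus N_{21}$. Here $N_{21}=q^2N_{12}^*$, and
\begin{multline*}
N_{12}=q\Big(\sum_{j\sim k}\Hom(\V^1_j,\V^2_k)+\Hom(W_1,\V^2)+\Hom(\V^1,W_2)\Big)\\-(1+q^2)\Hom(\V^1,\V^2).
\end{multline*}
For a K-theory class $N$ with Chern roots $x$, put $\Phi(N)=\prod(x+1)/x$. The formula for $N_{12}$ gives the following rule.

\begin{itemize}
\item[(N)] Adding a line with root $z$ to $\V^2_i$ multiplies $\Phi(N_{12})$ by the class $\xi_i(z)$ of the first factor. Removing such a line from $\V^1_i$ multiplies $\Phi(N_{12})$ by the class $\xi_i(z)$ of the second factor.
\end{itemize}

\subsection{$\sigma$-quiver varieties}
Define $i^\dagger$ by $\alpha_{i^\dagger}=-w_0\alpha_{\tau i}$, and put $W^\dagger_i=(W_{i^\dagger})^*$. Composing the transposition of representations, the diagram automorphism $\dagger$ and the reflection functor for $w_0$ gives the following; see \cite[\S9]{Na03} and \cite[\S\S3--4]{Li19}.

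\begin{prop}\label{prop:D}
There are isomorphisms $D:\M(W)\to\M(W^\dagger)$ of symplectic varieties and signs $s_i=s_{i^\dagger}$ with the following properties.
\begin{enumerate}
\item $D$ is natural for isomorphisms of $W$, commutes with $\C^\times$, and is compatible with direct sums.
\item $D$ maps the component of weight $\mu$ to the component of weight $-\tau\mu$.
\item $D^2$ is induced by the map $W\to W^{\dagger\dagger}$ which is $s_i$ times the canonical map on $W_i$.
\end{enumerate}
\end{prop}

Let $\epsilon=\pm1$. A \emph{form of type $\epsilon$} on $W$ is a nondegenerate bilinear form which pairs $W_i$ with $W_{i^\dagger}$ and satisfies $(x,x')=\epsilon s_i(x',x)$ for $x\in W_i$. It identifies $W^\dagger$ with $W$. Scalars act trivially on $\M(W)$, so $D$ becomes an involution $\sigma$. The \emph{$\sigma$-quiver variety} is $X(W)=\M(W)^\sigma$.

Let $T$ be the product of $\C^\times$ and a maximal torus of the isometry group $G_W$. Put $H(W)=H_T^*(X(W))$. Let $\F(W)$ be the cohomology of $\M(W)$, equivariant for $\C^\times$ and a maximal torus of $\prod GL(W_i)$.

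For any $W_1$, the space $W'=W_1^\dagger\oplus W\oplus W_1$ has a form of the same type as $W$. Let a one-dimensional torus with equivariant parameter $u$ act on the three summands with weights $-1,0,1$. Its fixed locus in $X(W')$ is
\[
\{(Dx_1,x,x_1)\}\cong X(W)\times\M(W_1).
\]
Label the three summands by $1^\dagger,0,1$. The part of the normal bundle with positive weights is
\begin{equation}\label{N+}
N_+=N_{01}\oplus N_{1^\dagger1}^\sigma .
\end{equation}
The second summand comes from $\M(W_1)$ and depends only on the type. On $W_1^\dagger\oplus W_1$, the involutions of the two types differ by the element acting by $-1$ on $W_1$ and by $1$ on $W_1^\dagger$. So the bundles $N^\sigma_{1^\dagger1}$ of the two types are complementary in $N_{1^\dagger1}$.

\subsection{Stable envelopes}
Let $Y$ be a quiver variety or a $\sigma$-quiver variety. It is smooth, symplectic, and projective over an affine cone, so its equivariant cohomology is free. Its Steinberg variety $Y\times_{\M_0}Y$ is isotropic by \cite[Thm.~7.2]{Na98}. Hence $\pi|_Y$ is semismall, and each component of $Y$ is a symplectic resolution of its affinization.

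A \emph{Steinberg cycle} is a linear combination of Lagrangian components of $Y\times_{\M_0}Y$. These cycles form a semisimple algebra $H_{\rm top}(Y\times_{\M_0}Y)$ \cite[Ch.~8]{CG97}. By freeness, a Steinberg cycle acts by zero on equivariant cohomology if and only if it does so on ordinary cohomology.

Let $A$ be a torus acting on $Y$ through the framing. For a chamber, let $N_\pm$ be the attracting and repelling parts of the normal bundle of $Y^A$. We normalize the stable envelope $\St$ so that its diagonal term is $e(N_-)$, with no sign. We use the following facts from \cite[Ch.~3--5]{MO19}.

\begin{itemize}
\item[(S1)] $\St$ is given by a Lagrangian cycle in $Y\times_{\M_0}Y^A$, invariant under the symmetries which centralize $A$. Its restriction to $Y^A$ is $e(N_-)\mathsf L$. The operator $\mathsf L$ is unipotent for the attracting order and tends to $1$ as the parameters of $A$ tend to infinity.
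\item[(S2)] (Triangle lemma.) $\St$ is the composite of the stable envelope for a face of the chamber and the stable envelope inside the fixed locus of that face.
\item[(S3)] For $f\in H_T^*(Y)$, the operator $\St^{-1}f\,\St$ is polynomial in the parameters of $A$. For a Steinberg cycle $\Theta$, the operator $\St^{-1}\Theta\,\St$ is a Steinberg cycle of $Y^A$.
\item[(S4)] If $\dim A=1$, then $\St_-^{-1}\St_+=\kappa(1+r/u+O(u^{-2}))$, where $\kappa=(-1)^{\rk N_+}$ and $r$ is a Steinberg cycle of $Y^A$.
\end{itemize}

Write $\St(W_1,W_2)$ for the stable envelope of $\M(W_1\oplus W_2)$ in which $N_{12}$ is attracting. Put
\[
\check R_{12}=\St(W_2,W_1)^{-1}\St(W_1,W_2).
\]
The standard polarization differs from our normalization by a bicharacter $\eta:\Lambda\times\Lambda\to\{\pm1\}$ of the two degrees. It satisfies
\[
\varepsilon(\nu,\nu'):=\eta(\nu,\nu')\eta(\nu',\nu)=(-1)^{\rk N_{12}}=(-1)^{v\cdot w'+w\cdot v'+\sum c_{ij}v_iv'_j}.
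\]
The last fact combines \cite[Ch.~5]{MO19} with \cite{McB13,Na13}.

\begin{itemize}
\item[(S5)] $\g$ acts on $\F(W)$ by Nakajima's correspondences, up to signs, with weight $\mu$ on $\M(v,W)$. The map $\St(W_1,W_2)\eta$ is $\g$-linear. One has $\eta\check R_{12}\eta=\mathrm{flip}\circ R_{12}(u_1-u_2)$, where
\[
R_{12}(u)=1+(\Omega+c)/u+O(u^{-2})
\]
and $c$ is a scalar.
\end{itemize}
The sign of $\Omega$ is read off from $\Phi(N_{12})$, since $-\rk N_{12}=(\mu_1,\mu_2)+c$.

\section{K-matrices}\label{sec:K}

In this section we construct solutions of the reflection equation with the R-matrix of (S5), and we record their limits. The type is fixed.

\subsection{The reflection equation}
For framings $W_1,\dots,W_n$, let
\[
\St(W_1,\dots,W_n):H(W)\otimes\F(W_1)\otimes\dots\otimes\F(W_n)\to H\Big(W\oplus\bigoplus_a(W_a^\dagger\oplus W_a)\Big)
\]
be the stable envelope for the chamber $0<u_1<\dots<u_n$. The other chambers are obtained by permuting the $W_a$ and replacing some of them by $W_a^\dagger$. Put
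\[
\check K_1=\St(W_1^\dagger)^{-1}\St(W_1)=D_*\St_-^{-1}\St_+ .
\]
For $n=2$, the fixed loci of the walls $u_1=\pm u_2$ are products of $X(W)$ with a quiver variety. Those of the walls $u_a=0$ are products of a $\sigma$-quiver variety with a quiver variety. Cross the four walls in the two possible orders and use (S2). This gives, as in \cite{Li19},
\begin{equation}\label{RE0}
\check R_{2^\dagger1^\dagger}\check K_2\check R_{1^\dagger2}\check K_1=\check K_1\check R_{2^\dagger1}\check K_2\check R_{12}.
\end{equation}
Each $\check K$ acts on $H(W)$ and on the factor adjacent to it. No signs occur, because of our normalization.

\subsection{The twist}
Let $\widetilde\cS$ be the algebra with basis $\gamma_\nu$, $\nu\in\Lambda/2\Lambda$, and product $\gamma_\nu\gamma_{\nu'}=\eta(\nu,\nu')\gamma_{\nu+\nu'}$. The pairing $\varepsilon$ is nondegenerate, so $\widetilde\cS=\End\widetilde S$ for a vector space $\widetilde S$. Put $\widehat H(W)=H(W)\otimes\widetilde S$.

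Let $\Gamma$ act on $\widehat H(W)\otimes\F(W_1)$ by $\gamma_\nu$ on the part of $\F(W_1)$ of degree $\nu$. Define
\begin{equation}\label{Kdef}
\K(u)=\Gamma\,\kappa\,\St_-^{-1}\St_+\,\Gamma^{-1}=1+r/u+O(u^{-2}),\qquad \mathsf G=\Gamma D_*\kappa\,\Gamma^{-1}.
\end{equation}
From now on $r$ denotes this twisted coefficient. We have $\Gamma\check K\Gamma^{-1}=\mathsf G\K$. Moreover $\mathsf G=\sum_\nu g_\nu\otimes D_*|_\nu$, where
\begin{equation}\label{gnu}
g_\nu=\pm\,\varepsilon(\nu_0,\nu)\,\gamma_{\nu+D\nu}\in\End\widehat H(W)
\end{equation}
and $\nu_0$ is the degree on $X(W)$.

On $\widehat H(W)\otimes\F(W_1)\otimes\F(W_2)$ put $U=\gamma_{\nu_1}\gamma_{\nu_2}=\eta(\nu_1,\nu_2)\gamma_{\nu_1+\nu_2}$. The first expression shows that $U\check K_1U^{-1}=\mathsf G_1\K_1$. The second shows that $U\check RU^{-1}=\eta\check R\eta$, because $\check R$ preserves the total degree. Conjugating \eqref{RE0} by $U$ and removing the flips, we get
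\begin{multline}\label{RE1}
R_{2^\dagger1^\dagger}(u_1-u_2)\,\mathsf G_2\K_2(u_2)\,R_{1^\dagger2}(-u_1-u_2)\,\mathsf G_1\K_1(u_1)\\
=\mathsf G_1\K_1(u_1)\,R_{2^\dagger1}(-u_1-u_2)\,\mathsf G_2\K_2(u_2)\,R_{12}(u_1-u_2).
\end{multline}

\subsection{Limits}
By the \emph{entries} of $\K$ we mean its matrix entries in $\F(W_1)$. They are operators on $\widehat H(W)$.

\begin{prop}\label{prop:lim}
\begin{enumerate}
\item The $g_\nu$ generate a commutative semisimple algebra $\cZ$ which commutes with all entries of all $\K$.
\item On each joint eigenspace of $\cZ$ there is an involution $\theta$ of $\g$ with $\mathsf G^{-1}x\mathsf G=\theta(x)$ for all $W_1$. After a rescaling of the Chevalley generators it is given by \eqref{theta}.
\item With $\Omega^\theta=(\theta\otimes1)\Omega$, we have
\begin{equation}\label{lim}
[\K_1(u),\,r_2-\Omega-\Omega^\theta]=0,\qquad [\Omega,\,r_1+r_2-\hf\Omega^\theta]=0 .
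\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Letting $u_2\to\infty$ in \eqref{RE1} shows that $\mathsf G_2$ commutes with $\mathsf G_1\K_1$. The $g_\nu$ have finite order, so (1) follows.

Restrict to an eigenspace of $\cZ$. Let $u_1,u_2\to\infty$ with $u_1-u_2$ fixed, and then with $u_1+u_2$ fixed. We obtain
\[
(\mathsf G_1\mathsf G_2)^{-1}R_{2^\dagger1^\dagger}\mathsf G_1\mathsf G_2=R_{12},\qquad
R':=\mathsf G_1^{-1}R_{1^\dagger2}\mathsf G_1=\mathsf G_2^{-1}R_{2^\dagger1}\mathsf G_2 .
\]
The traceless first order terms of the second identity give $\mathsf G_1^{-1}\Omega\mathsf G_1=\mathsf G_2^{-1}\Omega\mathsf G_2$. So each $\mathsf G_a$ induces an automorphism $\theta_a$ of $\g$, and $\theta_1=\theta_2^{-1}$ for all $W_1,W_2$. Hence all $\theta_a$ equal one involution $\theta$. By Proposition~\ref{prop:D}(2), $\theta(e_j)=c_jf_{\tau j}$, and $\theta^2=1$ gives $c_j=c_{\tau j}$. Rescaling $e_j$ by $t_j$ and $f_j$ by $t_j^{-1}$ multiplies $c_j$ by $t_jt_{\tau j}$. This proves (2).

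Now \eqref{RE1} reads $R_{12}\K_2R'\K_1=\K_1R'\K_2R_{12}$, with $R'=1-(\Omega^\theta+c')/(u_1+u_2)+\cdots$. The first order term at $u_2=\infty$, with $u_1$ fixed, is the first identity in \eqref{lim}. The first order term at $u_2=\infty$, with $u_1-u_2$ fixed, shows that $R_{12}(u_1-u_2)$ commutes with $r_1+r_2-\hf\Omega^\theta$. This gives the second identity.
\end{proof}

We always normalize the Chevalley generators as in (2). We choose $t_j=1$ for $j\in I_\tau$ with $j\ne\tau j$. By \eqref{gnu}, the original $c_j$ is a locally constant function on $X(W)$ times $\gamma_{\alpha_j}\gamma_{\alpha_{\tau j}}$. Here $\alpha_j$ stands for the degree with $v=\alpha_j$ and $w=0$. For $j=\tau j$ the element $c_j$ is a scalar, since $\mu=-\tau\mu$ on $X(W)$.

\begin{prop}\label{prop:tensor}
Let $W'=W_1^\dagger\oplus W\oplus W_1$. The map
\[
\widehat\St=\St(W_1)\Gamma^{-1}:\widehat H(W)\otimes\F(W_1)\to\widehat H(W')
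\]
intertwines the operators $g_\nu$. It identifies the K-matrix of $X(W')$ with $R'\K_2R_{12}$, and hence its first coefficient with $r_2-\Omega-\Omega^\theta$ plus a scalar.
\end{prop}

\begin{proof}
By (S2), $\St(W_1)$ identifies the operator $\check K_2$ of $X(W')$ with $\check R_{2^\dagger1}\check K_2\check R_{12}$. Conjugation by $U$ turns this into $\mathsf G_2R'\K_2R_{12}$. Now expand at $u_2=\infty$.
\end{proof}

\section{Gauss decomposition}\label{sec:GD}

In this section we define current generators and verify the relations of $\Yi$.

\subsection{Gaussian generators}
A point of $X(W')$ that has a limit in the positive chamber is attracted to the component whose $v_1$ is the dimension of the subrepresentation generated by $W_1$. This dimension is lower semicontinuous. So the off-diagonal part of $\mathsf L_+$ in (S1) strictly decreases $v_1$. Exchanging $W_1$ and $W_1^\dagger$, we see that the off-diagonal part of $\mathsf L_-$ strictly increases $v_1$. Therefore
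\begin{equation}\label{gauss}
\K=L\,d\,L',\qquad L=\Gamma\kappa\,\mathsf L_-^{-1}\kappa\,\Gamma^{-1},\qquad d=\Phi(N_+),\qquad L'=\Gamma\mathsf L_+\Gamma^{-1}
\end{equation}
is a Gauss decomposition. By (S3), for $f\in H_T^*(X(W'))$ restricted to the fixed locus,
\begin{equation}\label{poly}
L\,f\,L^{-1}\quad\text{is polynomial in }u .
\end{equation}

Now let $W_1$ be a line at the node $i$. Write $\F_i=\F(W_1)$ and $z=u+\hf-\frac{\mathsf h}4$. The components of $\M(W_1)$ with $\sum v_k\le2$ are points. They give the vectors
\[
|0\rangle,\qquad |1\rangle=f_i|0\rangle,\qquad |(j)\rangle=f_jf_i|0\rangle\quad(j\sim i).
\]
Passing from $0$ to $1$ adds the root $z$ to $\V_i$. Passing from $1$ to $(j)$ adds the root $z+\hf$ to $\V_j$.

The point $D0$ has lowest weight. It is the indecomposable projective module of the preprojective algebra at $i^\dagger$, whose socle lies at the node $\tau i$ in degree $\mathsf h-2$. Hence passing from $D0$ to $D1$ removes the root $-z$ from $\V_{\tau i}$. Passing from $D1$ to $D(j)$ removes the root $-z-\hf$ from $\V_{\tau j}$.

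Write $\K_{ac}$, $L_{ac}$, $r_{ac}$ for entries, and $d_a$ for diagonal entries. Define
\begin{gather*}
b_i(z)=-L_{10},\qquad \mathring h_i(z)=d_1d_0^{-1},\\
h_i(z)=\begin{cases}(1+\frac1{4z})\,\mathring h_i(z)&\text{if }c_{i,\tau i}=-1,\\ \mathring h_i(z)&\text{otherwise.}\end{cases}
\end{gather*}
By \eqref{N+} and (N), $h_i(z)=\varkappa_i(z)\xi_i(z)$ for a scalar $\varkappa_i(z)$ which depends only on the type.

Let $\gamma_j$ be the multiple of $\gamma_{\alpha_j}$ with $\gamma_j^2=1$. By (S1) and our choice of the $t_j$, we have
\[
b_i(z)=\sfb_i(z)\otimes\gamma_{\bar\imath},\qquad \sfb_i(z)\in z^{-1}\A[[z^{-1}]].
\]
By (S1) and (S4), the leading coefficient $\sfb_{i,0}$ is a $G_W$-invariant Steinberg cycle.

\begin{thm}\label{thm:rel}
The series $h_i(z)$ and $b_i(z)$ define a homomorphism $\widetilde\varphi:\Yi\to\A\otimes\widetilde\cS$. Under $\widehat\St$, the $\kk$-module $\widehat H(W')$ corresponds to the tensor product $\widehat H(W)\otimes\F(W_1)$.
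\end{thm}

The rest of this section is the proof. The $h_{i,r}$ commute because they are cohomology classes. We write $\langle\,\cdot\,\rangle_-$ for the part of a series with negative powers of $z$.

\subsection{Relation \eqref{R2}}
For a polynomial $p$, let $p(\V_k)$ be the sum of $p(a)$ over the roots of $\V_k$. Apply \eqref{poly} to $f=p(\V_k)$ and take the entry $(1,0)$ in $\F_j$. The restrictions of $f$ to the components $1$ and $0$ differ by $\delta_{jk}p(z)-\delta_{\tau j,k}p(-z)$. Hence
\begin{equation}\label{shift}
[p(\V_k),b_j(z)]=\big\langle\big(\delta_{\tau j,k}p(-z)-\delta_{jk}p(z)\big)b_j(z)\big\rangle_- .
\end{equation}
The coefficients of $\log\xi_i(u)$ are linear combinations of such classes and scalars. So conjugation by $\xi_i(u)$ multiplies the argument of $b_j[\,\cdot\,]$ by the factor by which \eqref{xi} changes when a root $z$ is removed from $\V_j$ and a root $-z$ is added to $\V_{\tau j}$. This is \eqref{R2}.

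Put $f=-\hf\sum_kc_1(\V_k)$ and $\partial=\operatorname{ad}f$. By \eqref{shift},
\begin{equation}\label{der}
\partial b_{j,r}=b_{j,r+1},\qquad \partial h_{j,r}=0 .
\end{equation}

\subsection{Consequences of the limits}
Take the entry $(1,0)$ in the second factor $\F_j$ of the first identity in \eqref{lim}. The entries of $r_2$, $\Omega$ and $\Omega^\theta$ are $-b_{j,0}$, $e_j$ and $-f_{\tau j}$. Thus, for every $W_1$,
\begin{equation}\label{inv}
[b_{j,0}+y_j,\ \K(u)]=0 .
\end{equation}
The same entry in Proposition~\ref{prop:tensor} shows that $\widehat\St$ identifies $b_{j,0}$ with $b_{j,0}+y_j$. The element $h_{j,0}$ equals $(\mu,\alpha_j)$ plus a constant. So the second assertion of Theorem~\ref{thm:rel} will follow from the first.

Now work in $\F_i$. By \eqref{gauss}, $\K_{a0}=L_{a0}d_0$ and $\K_{a1}=L_{a0}\K_{01}+L_{a1}d_1$. Also $y_j|0\rangle=-\delta_{\tau j,i}|1\rangle$ and $\langle0|y_j=\delta_{ij}\langle1|$. The entries $(a,0)$ and $(0,0)$ of \eqref{inv} are therefore
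\begin{align*}
[b_{j,0},L_{a0}d_0]&=-\delta_{\tau j,i}(L_{a0}\K_{01}+L_{a1}d_1)-(y_jL)_{a0}d_0,\\
[b_{j,0},d_0]&=-\delta_{\tau j,i}\K_{01}-\delta_{ij}L_{10}d_0 .
\end{align*}
Together they give
\begin{equation}\label{star}
[b_{j,0},L_{a0}]=-\delta_{\tau j,i}L_{a1}\mathring h_i-(y_jL)_{a0}+\delta_{ij}L_{a0}L_{10}.
\end{equation}
Set $\langle(j)|=0$ and $L_{(j)0}=0$ unless $j\sim i$. Then $\langle1|y_j=\langle(j)|-\delta_{\tau j,i}\langle0|$. For $a=1$ we get
\begin{equation}\label{C}
C(z):=[b_{j,0},b_i(z)]=\delta_{\tau j,i}(\mathring h_i(z)-1)-\delta_{ij}b_i(z)^2+L_{(j)0}.
\end{equation}

Next let $j\sim i$, and consider $\F_i\otimes\F_j$. The operator $\bar\Omega=\Omega-(\omega_i,\omega_j)$ kills $|0,0\rangle$ and $|1,0\rangle$. Using the dual root vectors $[e_i,e_j]$ and $[f_j,f_i]$, one finds
\[
\langle(j),0|\,\bar\Omega=-\langle(j),0|+\langle1,1|-\langle0,(i)| .
\]
By the second identity in \eqref{lim}, this covector vanishes on the images of $|1,0\rangle$ and $|0,0\rangle$ under $r_1+r_2-\hf\Omega^\theta$. The operator $\Omega^\theta$ changes the height of the total weight by an even number, so it does not contribute for $|1,0\rangle$. For $|0,0\rangle$ it contributes $\langle1,1|\Omega^\theta|0,0\rangle=-\delta_{\tau j,i}$. Indicating the module by a superscript, we obtain
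\begin{equation}\label{two}
r^{i}_{(j)1}=r^j_{10}=-b_{j,0},\qquad r^i_{(j)0}+r^j_{(i)0}=\hf\delta_{\tau j,i}.
\end{equation}

\subsection{Relations \eqref{R3} and \eqref{R4}}
Let $Q(r,s)$ be the difference of the two sides of either relation. By \eqref{der}, $\partial Q(r,s)=Q(r+1,s)+Q(r,s+1)$. So it suffices to treat $r=0$.

For $c_{ij}=0$, relation \eqref{R4} with $r=0$ is \eqref{C}, and \eqref{R3} follows from \eqref{R4}. In general, by \eqref{der}, relation \eqref{R3} with $r=0$ is equivalent to
\begin{equation}\label{goal}
\langle(\partial-2z)C(z)\rangle_-=\tfrac{c_{ij}}2\{b_{j,0},b_i(z)\}-2\delta_{\tau j,i}\langle zh_i(z)\rangle_- .
\end{equation}
For $j=i$ we have $\partial b_i(z)=zb_i(z)-b_{i,0}$. Hence $(\partial-2z)b_i(z)^2=-\{b_{i,0},b_i(z)\}$, and \eqref{goal} follows from \eqref{C}.

Let $j\sim i$. Apply \eqref{poly} to the divisor class $f$ of $X(W')$, with restrictions $f_a$. We have $f_1=f_0-z$ and $f_{(j)}=f_0-2z-\hf$. The commutator $[L,f]$ is bounded at infinity. So the polynomial $P=LfL^{-1}$ equals $f$ plus the constant term of $[L,f]$. In particular $P_{(j)1}=r_{(j)1}=-b_{j,0}$ by \eqref{two}. The entry $((j),0)$ of $PL=Lf$ now gives
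\[
\langle(\partial-2z)L_{(j)0}\rangle_-=\hf L_{(j)0}-b_{j,0}b_i(z).
\]
Substitute $L_{(j)0}=C(z)-\delta_{\tau j,i}(\mathring h_i-1)$. We obtain
\[
\langle(\partial-2z)C(z)\rangle_-=-\hf\{b_{j,0},b_i(z)\}-2\delta_{\tau j,i}\big\langle(z+\tfrac14)\mathring h_i(z)\big\rangle_- ,
\]
which is \eqref{goal}.

\subsection{The remaining relations}
If $c_{i,\tau i}\ne-1$, the leading term of \eqref{C} gives $h_{i,0}=[b_{\tau i,0},b_{i,0}]$. Hence $h_{\tau i,0}=-h_{i,0}$. If $j=\tau i\sim i$, the leading term gives
\begin{equation}\label{adj}
[b_{j,0},b_{i,0}]=h_{i,0}-\tfrac14+r^i_{(j)0}.
\end{equation}
Add this to the same identity with $i$ and $j$ exchanged, and use \eqref{two}. We get $h_{i,0}+h_{j,0}=0$. This completes \eqref{R1}.

For \eqref{R5}, first let $j\sim i$ and $j\ne\tau i$. The leading term of \eqref{star} is $[b_{j,0},r_{a0}]=-(y_jr)_{a0}$. We have
\[
\langle1|y_j^2=\langle1|e_j(e_j-f_{\tau j})=-\delta_{\tau j,j}\langle1| .
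\]
Since $r_{10}=-b_{i,0}$, this gives \eqref{R5}.

Finally let $j=\tau i\sim i$. In $\F_i$ we have $\langle(j)|y_i=-\langle1|$, because $f_if_jf_i|0\rangle=0$. So the leading term of \eqref{star} for $b_{i,0}$ gives $[b_{i,0},r_{(j)0}]=r_{10}=-b_{i,0}$. By \eqref{R2}, $[h_{i,0},b_{i,0}]=3b_{i,0}$. Bracketing \eqref{adj} with $b_{i,0}$ yields $[b_{i,0},[b_{i,0},b_{j,0}]]=4b_{i,0}$. Theorem~\ref{thm:rel} is proved. \qed

\section{The two types}\label{sec:types}

In this section we compute $\varkappa_i(u)$, reduce $\widetilde\cS$ to $\cS$, and finish the proof of Theorem A.

\subsection{The vacuum module}
We call $\widehat H(0)=\widetilde S$ the vacuum module.

\begin{prop}\label{prop:vac}
If $c_{i,\tau i}=0$, then $\varkappa_i=1$. If $c_{i,\tau i}=-1$, the two types give the two values $1\pm\frac1{4z}$. If $\tau$ has fixed nodes, then one type has $\varkappa_i=1$ at all of them, and the other has $\varkappa_i=1-\frac1{4z^2}$ at all of them. On the vacuum module, $b_{i,0}=0$ except at fixed nodes in the latter type, where $b_{i,0}^2=-\frac14$.
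\end{prop}

\begin{proof}
For $W=0$ we have $\xi_i=1$ and $\partial=0$, so $b_i(z)=b_{i,0}/z$. If $i\neq\tau i$, then $b_{i,0}=0$ by \eqref{R2}. Now \eqref{C} gives $\varkappa_i=1$ for $c_{i,\tau i}=0$, and $\varkappa_i=1+b_{i,0}^2/z^2$ for $i=\tau i$. For $c_{i,\tau i}=-1$, \eqref{R3} gives $\varkappa_i\in1+\C z^{-1}$.

The bundles $N^\sigma_{1^\dagger1}$ of the two types are complementary. By (N), the product of the two values of $\mathring h_i(z)$ for $W=0$ is therefore $\xi_i(z)|_{D0}\cdot\xi_{\tau i}(-z)|_1$.

Consider the three-term complex $\V_k\to W_k\oplus\bigoplus_{l\sim k}\V_l\to\V_k$ at the point $D0$. Its only cohomology is the socle, since the module is stable and of lowest weight. So $\xi_k(x)|_{D0}$ equals $(x+z-1)/(x+z)$ for $k=\tau i$, and $1$ otherwise. At the point $1$ we use \eqref{xi} directly. The product is
\[
\frac{2z-1}{2z}\cdot\frac{2z+1}{2z}\quad\text{if }i=\tau i,\qquad\qquad \frac{4z-1}{4z+1}\quad\text{if }c_{i,\tau i}=-1 .
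\]
So the product of the two values of $\varkappa_i$ is $1-\frac1{4z^2}$, respectively $1-\frac1{16z^2}$. This determines the two values.

The fixed nodes form a connected subdiagram. By \eqref{R5}, if $b_{j,0}=0$ at a fixed node, then $b_{i,0}=0$ at its neighbors. So the same type has $\varkappa_i=1$ at all fixed nodes.
\end{proof}

The type with $\varkappa_i=1-\frac1{4z^2}$ is, by definition, the \emph{spin type}. The pair is of type AIII exactly when $\tau$ fixes at most one node. Otherwise $\kk$ is semisimple.

\begin{lem}\label{lem:int}
Let $\kk$ be semisimple, let the type be tensor, and let $j=\tau j$. Then $b_{j,0}$ acts semisimply on $\widehat H(W)$ with eigenvalues in $\sqrt{-1}\,\Z$. The operator $m_j=\exp(\pi b_{j,0})$ is an involution given by a Steinberg cycle. It commutes with all $h_i(u)$, and $m_jb_i(u)=(-1)^{c_{ij}}b_i(u)m_j$.
\end{lem}

\begin{proof}
The algebra $U(\kk)$ acts through a finite-dimensional quotient, and $y_j$ is a semisimple element of $\kk$. So $b_{j,0}$ is semisimple. To find its eigenvalues, specialize the equivariant parameters, so that $\widehat H(W)$ becomes finite-dimensional.

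The currents $h_j(u),b_j(u)$ satisfy the relations of type $A_1$. These define the special twisted Yangian of $\mathfrak o_2$ \cite{LWZ23}. Each finite-dimensional simple module over it is a subquotient of the tensor product of a one-dimensional module and a finite-dimensional $Y(\mathfrak{sl}_2)$-module \cite[\S4.4]{Mol07}. On a one-dimensional module, $b_{j,0}=s$ and $h_j(u)=1+s^2/u^2$. On the tensor product, the eigenvalues of $b_{j,0}$ lie in $s+\sqrt{-1}\,\Z$. By \cite[Thm.~C]{Lu26}, those of $h_j(u)$ have the form $(1+s^2/u^2)\,x(u)x(-u)$, where $x(u)$ is an eigenvalue of the Cartan current of $Y(\mathfrak{sl}_2)$.

The function $x(u)$ is a product of factors $\big(\frac{u-a+1/2}{u-a-1/2}\big)^{\pm1}$. By \eqref{xi}, so is every eigenvalue of $h_j(u)=\xi_j(u)$. The divisors of such factors vanish when pushed forward to $\C/\Z$. Hence $s\in\sqrt{-1}\,\Z$.

It follows that $m_j=\cosh(\pi\sfb_{j,0})$ is an involution given by a Steinberg cycle. By \eqref{inv}, $m_j\exp(\pi y_j)$ commutes with $\K$. The operator $\exp(\pi y_j)$ acts on vectors of weight $\mu$ by $(-1)^{(\mu,\alpha_j)}$. This gives the commutation relations.
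\end{proof}

\subsection{Reduction of the twisting algebra}
Grade $\Yi$ by $(\Z/2)^{I_\tau}$, placing $b_{i,r}$ in degree $\bar\imath$ and $h_{i,r}$ in degree zero.

\begin{lem}\label{lem:red}
Let $n_j\in\A$, for $j\in I_\tau$, be commuting involutions which commute with all $h_i(u)$. Suppose that $n_j\sfb_k(u)=\sigma_{j\bar k}\sfb_k(u)n_j$, with signs satisfying $\sigma_{jj}=1$. Let $\gamma'_j$ be involutions in an algebra, with
\[
\gamma'_j\gamma'_k=\sigma_{jk}\sigma_{kj}(-1)^{c_{jk}}\gamma'_k\gamma'_j .
\]
Then $h_k(u)\mapsto\varkappa_k(u)\xi_k(u)$ and $b_k(u)\mapsto\sfb_k(u)n_{\bar k}\otimes\gamma'_{\bar k}$ define a homomorphism $\varphi$. On any $\A$-module, $\varphi$ and $\widetilde\varphi$ kill the same homogeneous elements. The last assertion also holds for $U(\kk)$ and modules over the Steinberg cycles, if the $n_j$ are such cycles.
\end{lem}

\begin{proof}
Evaluate a word in the generators by either assignment, and move the factors $n,\gamma,\gamma'$ to the right into a standard order. This produces a sign. Exchanging adjacent letters $b_j,b_k$ changes both signs by $(-1)^{c_{\bar\jmath\bar k}}$. Deleting two adjacent letters of the same degree changes neither. So the ratio of the two signs depends only on the degree of the word. Since the defining relations are homogeneous, the lemma follows.
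\end{proof}

We choose the $n_j$ as follows. Orient the edges of $I_\tau$ that have a non-fixed endpoint away from the fixed nodes. If there are no fixed nodes, orient them along the path $I_\tau$. For such an edge $j\to k$ put $n_j=(-1)^{v_k}$. This operator anticommutes with $\sfb_k$ and $\sfb_{\tau k}$ and commutes with the other $\sfb_l$.

In the tensor type with $\kk$ semisimple, color the fixed nodes alternately black and white. If a fixed node has a non-fixed neighbor, let it be white. Put $n_j=m_j$ for the black nodes.

All other $n_j$ are equal to $1$. With these choices we may take $\gamma'_j=1$, except at the generators of $\cS$, where $\gamma'_j=\gamma_j$. We obtain $\varphi:\Yi\to\A\otimes\cS$. The operator $m_j$ is locally constant or, more generally, a function of $\sfb_{j,0}$; in the statement of Theorem A the involution $n_{\bar\imath}$ is absorbed into $\sfb_i(u)$, and the description of $\sfb_i(u)$ there is understood up to this involution.

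\subsection{Proof of Theorem A}
Only the assertion on kernels remains. Let $W$ be a sum of $N$ pairs $W_a^\dagger\oplus W_a$, where $W_a$ is a line at a node $i_a$, with parameter $u_a$. By Theorem~\ref{thm:rel}, stable envelopes identify $\widehat H(W)$, after localization, with $\widetilde S\otimes\F_{i_1}\otimes\dots\otimes\F_{i_N}$.

By (S1) and (S3), the divisor class $f$ acts by a polynomial of degree one in the $u_a$. Up to a scalar, its leading term is $-\sum_au_a\sum_kv_k^{(a)}$. So by \eqref{der}, for $r\ge1$, the operator $b_{i,r}$ has degree at most $r$, with top term
\[
\sum_au_a^r\big(e_i-(-1)^rf_{\tau i}\big)^{(a)} .
\]
Thus $\operatorname{gr}\Yi=U(\g[z]^\theta)$ acts on the associated graded space as on the tensor product of the vacuum module and the evaluation modules at $u_1,\dots,u_N$. Such modules separate the elements of $U(\g[z]^\theta)$. So the homomorphisms $\widetilde\varphi$ are jointly injective.

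Let $J$ be the joint kernel of the homomorphisms $\varphi$. The intersection of the images of $J$ under all sign automorphisms is a graded ideal. It is zero by Lemma~\ref{lem:red}. Since $\Yi$ is a domain, $J=0$. \qed

\section{A Springer type construction}\label{sec:springer}

In this section $\kk$ is semisimple and the type is fixed. We use ordinary cohomology. This is allowed because all identities below are identities between Steinberg cycles.

\subsection{Statement}
Let $S$ be a simple $\cS$-module, regarded as a $\kk$-module through $\varphi$ for $W=0$. It is irreducible. It is trivial in the tensor type.

Let $W=W_1^\dagger\oplus W_1$ and $\mathfrak B=H_{\rm top}(Z)^{G_W}$. By (S3), $\Theta\mapsto\St_+^{-1}\Theta\,\St_+$ maps $\mathfrak B$ to the Steinberg cycles of $\M(W_1)$. Every Steinberg cycle of $\M(W_1)$ acts as an element of $U(\g)$. Indeed, only trivial local systems occur in the decomposition theorem for $\pi$ \cite[Prop.~15.3.2]{Na01}, and the multiplicity spaces are pairwise non-isomorphic irreducible $\g$-modules \cite[\S10]{Na98}. So every $\g$-submodule of $\F(W_1)$ is a $\mathfrak B$-module.

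\begin{thm}\label{thm:springer}
Let $V$ be a finite-dimensional irreducible $\g$-module. There is $W_1$, with $V\subset\F(W_1)$, for which the following hold.
\begin{enumerate}
\item For every simple $\mathfrak B$-constituent $E$ of $V$, the $\kk$-module $E\otimes S$ is irreducible.
\item There is a bijection $E\mapsto\mathcal L_E$ from these constituents to the irreducible $\kk$-constituents of $V\otimes S$. It preserves multiplicities, and $\mathcal L_E$ is a sign twist of $E\otimes S$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem B]
For the pairs considered here, $\pi_1(K)=\Z/2$. Every irreducible $K$-module occurs in some $V$. In the spin type, $S$ is not a $K$-module, since $b_{j,0}^2=-\frac14$ on it for a fixed node $j$. If an irreducible $\kk$-module $\mathcal L$ is not a $K$-module, then $\mathcal L\otimes S^*$ is one. So $\mathcal L$ occurs in some $V\otimes S$. Now apply Theorem~\ref{thm:springer}.
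\end{proof}

\subsection{A commutant}
Let $\mathfrak D\subset\mathfrak B$ be generated by the cycles $\sfb_{i,0}$ of Section~\ref{sec:GD} and the idempotents of the dimension vectors. Put $\mathfrak A=\mathfrak B\otimes\widetilde\cS$ and $\mathfrak A'=\mathfrak D\otimes\widetilde\cS$.

Through $\widehat\St$, the algebra $\mathfrak A$ acts on $\widetilde S\otimes\F(W_1)$ by elements of $\End(\widetilde S)\otimes U(\g)$. The element $1\otimes\gamma_\nu$ acts as $\gamma_\nu\otimes\varepsilon(\nu,\cdot)$.

Fix a primitive idempotent $e$ of $\cZ$. It lies in $\mathfrak A'$, by \eqref{gnu}. The $\gamma_\nu$ normalize $\cZ$ and act irreducibly on $\widetilde S$. So they permute the primitive idempotents transitively. Put $S_e=e\widetilde S$, and let $\mathcal U\subset\End S_e$ be the image of $U(\kk)$ on this part of the vacuum module.

\begin{lem}\label{lem:comm}
For a suitable $W_1$, the action of $e\mathfrak Ae$ on $S_e\otimes V$ commutes with $(\mathcal U\otimes\End V)^\kk$.
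\end{lem}

\begin{proof}
\emph{Step 1.} Let $W_1=W_a\oplus W_b$ and $x\in e\mathfrak Ae$. By (S2) and (S5), $x$ acts on $S_e\otimes\F(W_a)\otimes\F(W_b)$ through the coproduct of $U(\g)$. Let $x'$ be its action for the chamber $(W_a^\dagger,W_b)$. Both $x$ and $x'$ are independent of the parameters, and
\[
x'\,\mathsf G_a\K_a(u)=\mathsf G_a\K_a(u)\,x .
\]
Hence $x'\mathsf G_a=\mathsf G_ax$, and $x$ commutes with $r_a$.

Suppose that $\psi:W_a^\dagger\to W_a$ is an isomorphism. It extends to an isometry of $W$ which exchanges the two chambers. Since $\mathfrak B$ is $G_W$-invariant, $x'=\psi^{-1}x\psi$. So $x$ also commutes with $O_a=\psi\mathsf G_a\in GL(\F(W_a))$, and conjugation by $O_a$ induces $\theta$.

The element $x$ commutes with permutations of tensor factors. So it commutes with $r_a$ and $O_a$ placed in any factor of any decomposition of $W_1$.

\emph{Step 2.} For each orbit $\{i,i^\dagger\}$, take $W_a$ with one line at each node of the orbit. Let $O$ be the tuple of the operators $O_a$. An element $g\in G$ maps it to $g\theta(g)^{-1}O$. The set of elements $g\theta(g)^{-1}$ is closed in $G$ \cite{Ri82}. So the orbit of $O$ is closed.

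If $g$ fixes $O$, then $c=g\theta(g)^{-1}$ is central, and it is killed by $\omega_i$ for every $i=i^\dagger$. The involution $\theta$ acts on the characters of the center $Z(G)$ by $\dagger$. Each nontrivial invariant character is represented by a minuscule weight fixed by $\dagger$. So $c$ is killed by all invariant characters, and $c=\zeta\theta(\zeta)^{-1}$ with $\zeta\in Z(G)$. Hence the orbit is $G/KZ(G)$.

It follows that every $K$-invariant vector in a finite-dimensional $G/Z(G)$-module is the value at $O$ of a $G$-equivariant polynomial map.

\emph{Step 3.} The operators $r\in\End S_e\otimes\End\F_i$ are $\kk$-invariant by \eqref{inv}, and their entries include the $b_{i,0}$. So $\mathcal U$ lies in the span of the entries of products of such operators, placed in distinct factors.

By complete reducibility, each $t\in(\mathcal U\otimes\End V)^\kk$ is a sum of images of such products under $\kk$-maps
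\[
\End(\F_{i_1}\otimes\dots\otimes\F_{i_n})\to\End V .
\]
By Step 2, $t$ is therefore a sum of terms $(1\otimes\phi)(O')$ of the following form. The operator $O'$ is a product of operators $r_a$ and $O_a$ in distinct factors of a tensor product $\F'$ of modules $\F(W_a)$, and $\phi:\End\F'\to\End V$ is a $\g$-map.

Such a term is the composite of three maps: the coevaluation $V\to\F'\otimes\F'^*\otimes V$, the operator $O'$, and the $\g$-map $\F'\otimes\F'^*\otimes V\to V$ defined by $\phi$. Only finitely many $\F'$ are needed for a basis of $(\mathcal U\otimes\End V)^\kk$. The dual of $\F(W_a)$ is again the cohomology of a quiver variety, as a $\g$-module.

Choose $W_1$ so that $\F(W_1)$ is the product of all these $\F'\otimes\F'^*$ and of a factor containing $V$. Then $x$ commutes with each $O'$ by Step 1. It commutes with $\g$-maps because it comes from $\End(S_e)\otimes U(\g)$. So it commutes with $t$.
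\end{proof}

\subsection{Proof of Theorem~\ref{thm:springer}}
Choose $W_1$ as in Lemma~\ref{lem:comm}. The elements $\gamma_\nu$ which commute with $e$ span $\End S_e$, and they normalize $\mathcal U$. By the lemma, $\gamma_\nu\otimes\varepsilon(\nu,\cdot)$ commutes with the isotypic projectors of $S_e$. So $S_e$ is isotypic, say $S_e=S_1\otimes N$ with $S_1$ irreducible. Each such $\gamma_\nu$ then has the form $\gamma'\otimes\gamma''$.

Let $\mathcal R$ be the image of $U(\kk)$ in $\End(S_1\otimes V)$. By the lemma and the double commutant theorem, the image of $e\mathfrak Ae$ lies in $\mathcal R\otimes\End N$.

The image of $e\mathfrak A'e$ contains $\mathcal R\otimes1$, by Theorem~\ref{thm:rel}. It also contains $(\gamma'\otimes\varepsilon(\nu,\cdot))\otimes\gamma''$. The first factor must lie in $\mathcal R$, and it is invertible. So the image contains every $1\otimes\gamma''$, and these span $\End N$. Hence both $e\mathfrak Ae$ and $e\mathfrak A'e$ have image $\mathcal R\otimes\End N$.

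The identity is a sum of conjugates of $e$ in $\mathfrak A'$. So $\mathfrak B$ and $\mathfrak D$ have the same image in $\End V$, and this image is Morita equivalent to $\mathcal R$. We obtain a bijection $E\mapsto\mathcal L_E$ onto the constituents of $S_1\otimes V$. It preserves multiplicities, and $e(E\otimes\widetilde S)=\mathcal L_E\otimes N$.

We now prove (1). The idempotents of dimension vectors are polynomials in the $h_{i,0}$. In the tensor type, $m_j=\cosh(\pi\varphi(b_{j,0}))$. So $\varphi(U(\kk))=\mathfrak D$ in this type, and $E$ is irreducible.

In the spin type, let $j=\tau j$. By Theorem~\ref{thm:rel} and Proposition~\ref{prop:vac}, the eigenvalues of $\sfb_{j,0}$ lie in $\sqrt{-1}(\hf+\Z)$. So
\[
\exp(\pi\widetilde\varphi(b_{j,0}))=\sinh(\pi\sfb_{j,0})\otimes\gamma_j .
\]
Conjugation by this operator multiplies $\widetilde\varphi(b_{k,0})$ by $(-1)^{c_{jk}}$, and so does conjugation by $1\otimes\gamma_j$. Hence $\sinh(\pi\sfb_{j,0})$ acts on $E$ by a nonzero scalar. It follows that $\exp(\pi\varphi(b_{j,0}))$ acts on $E\otimes S$ as a nonzero multiple of $n_j\otimes\gamma_j$. So the image of $U(\kk)$ contains that of $\mathfrak D\otimes\cS$, and $E\otimes S$ is irreducible.

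Finally, the common annihilator of all sign twists of $E\otimes S$ is a graded ideal of $U(\kk)$. By Lemma~\ref{lem:red}, it kills $E\otimes\widetilde S$. So $\mathcal L_E$ is a sign twist of $E\otimes S$. For the same reason, $S_1$ is a sign twist of $S$. Sign automorphisms come from the maximal torus of $G$, so they preserve the isomorphism class of $V$. Twisting all $\mathcal L_E$ by one sign automorphism, we may therefore replace $S_1$ by $S$. This proves (2). \qed

\begin{thebibliography}{LWZ25}
\bibitem[CG97]{CG97} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[DM19]{DM19} Z. Dong and H. Ma, \emph{Twisted Yangians and Steinberg varieties of type C}, preprint, 2019.
\bibitem[HKL15]{HKL15} G. Hainke, R. K\"ohl and P. Levy, \emph{Generalized spin representations}, M\"unster J. Math. 8 (2015).
\bibitem[Li19]{Li19} Y. Li, \emph{Quiver varieties and symmetric pairs}, Represent. Theory 23 (2019), 1--56.
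\bibitem[Lu26]{Lu26} K. Lu, \emph{Minimalistic presentation and coideal structure of twisted Yangians}, arXiv:2511.07136.
\bibitem[LWZ23]{LWZ23} K. Lu, W. Wang and W. Zhang, \emph{A Drinfeld type presentation of twisted Yangians}, arXiv:2308.12254.
\bibitem[LWZ25]{LWZ25} K. Lu, W. Wang and W. Zhang, \emph{Affine $\imath$quantum groups and twisted Yangians in Drinfeld presentations}, Comm. Math. Phys. 406 (2025).
\bibitem[LZ24]{LZ24} K. Lu and W. Zhang, \emph{A Drinfeld type presentation of twisted Yangians of quasi-split type}, arXiv:2408.06981.
\bibitem[LXY26]{LXY26} L. Luo, Z. Xu and Y. Yang, \emph{K-theoretic construction of affine quantum Schur algebras and iquantum groups with unequal parameters}, arXiv:2606.15722.
\bibitem[McB13]{McB13} M. McBreen, \emph{Quantum cohomology of hypertoric varieties and geometric representations of Yangians}, Ph.D. thesis, Columbia University, 2013.
\bibitem[MO19]{MO19} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
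\bibitem[Mol07]{Mol07} A. Molev, \emph{Yangians and classical Lie algebras}, Amer. Math. Soc., 2007.
\bibitem[Na98]{Na98} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. 91 (1998), 515--560.
\bibitem[Na01]{Na01} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001), 145--238.
\bibitem[Na03]{Na03} H. Nakajima, \emph{Reflection functors for quiver varieties and Weyl group actions}, Math. Ann. 327 (2003), 671--721.
\bibitem[Na13]{Na13} H. Nakajima, \emph{Quiver varieties and tensor products, II}, in: Symmetries, integrable systems and representations, Springer, 2013.
\bibitem[Na25]{Na25} H. Nakajima, \emph{Instantons on ALE spaces for classical groups, involutions on quiver varieties, and quantum symmetric pairs}, arXiv:2510.13007.
\bibitem[Ri82]{Ri82} R. W. Richardson, \emph{Orbits, invariants, and representations associated to involutions of reductive groups}, Invent. Math. 66 (1982), 287--312.
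\bibitem[Sch79]{Sch79} M. Scheunert, \emph{Generalized Lie algebras}, J. Math. Phys. 20 (1979), 712--720.
\bibitem[SW24]{SW24} C. Su and W. Wang, \emph{Affine $\imath$quantum groups and Steinberg varieties of type C}, preprint, 2024.
\bibitem[Va00]{Va00} M. Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys. 53 (2000), 273--283.
\end{thebibliography}

\end{document}
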